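# The full height field of the Abelian sandpile in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study all height variables, and more generally all local observables, of the stationary Abelian sandpile in $\mathbb Z^d$, $d\ge3$. For $d\ge5$ we determine the asymptotics of every $k$-point function. Up to constant factors, the limiting cumulants are those of the Wick square of the Gaussian free field itself, and not of its gradient. In particular the covariance of two heights is asymptotic to a negative multiple of $|x|^{4-2d}$, whereas for the height-one field it decays like $|x|^{-2d}$. For $d=3$ and $d=4$ we prove upper bounds on all $k$-point functions, which for the covariance are $|x|^{-4}\log^4|x|$ and $|x|^{-4}\log^{-2}|x|$ respectively. As a consequence, in every dimension $d\ge3$ the rescaled height field converges to non-degenerate white noise in the optimal local Hölder spaces.

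## 1 Introduction

The Abelian sandpile of Bak, Tang and Wiesenfeld [5] and Dhar [9] is the basic model of self-organized criticality; see Járai [14] for a survey. On a finite set $V\subset\mathbb Z^d$, its stationary law $\nu_V$ is uniform on the recurrent height configurations $\eta:V\to\{1,\dots,2d\}$. As $V\uparrow\mathbb Z^d$ it converges to a measure $\nu$ (Athreya and Járai [4], Járai and Redig [15]). One would like to know how the heights are correlated and which continuum fields describe them.

For height one the answer is known, because the burning bijection [24] turns $\{\eta(x)=1\}$ into a local event of the uniform spanning tree. Majumdar and Dhar [23] showed that the covariance of these events decays like $|x|^{-2d}$. Scaling limits of the cumulants and Gaussian fluctuations were obtained by Dürre [10], and for minimal subconfigurations by Kassel and Wu [19]. Cipriani, Hazra, Rapoport and Ruszel [8], whose paper is our starting point, found that the planar height-one cumulants are $-2$ times those of a multiple of the gradient squared of the Gaussian free field. Later developments include [7, 2, 11].

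The other heights depend on the connectivity of the tree, which is not local. In $d=2$ they have been studied through planarity and logarithmic conformal field theory [27, 17, 25]. For $d\ge3$, the strongest general estimate we know of is the power-law rate of convergence of $\nu_V$ to $\nu$ due to Gamlin and Járai [13]. To our knowledge the order of the covariance, its summability and the central limit theorem were all open in these dimensions.

### $k$-point correlation functions

Let $d\ge5$, let $U\subset\mathbb R^d$ be a smooth bounded domain with Green's function $G_U$, and consider the sandpile on $U_\varepsilon=U/\varepsilon\cap\mathbb Z^d$. We prove that for $k\ge2$ distinct points the joint cumulants satisfy

$$\lim_{\varepsilon\to0}\varepsilon^{(2-d)k}\,\kappa\big(\eta(x^{(1)}_\varepsilon),\dots,\eta(x^{(k)}_\varepsilon)\big)=(-1)^{k-1}\mathsf c^k\sum_{\sigma\text{ cyclic}}\prod_{j=1}^kG_U\big(x^{(j)},x^{(\sigma(j))}\big),\tag{1}$$

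where $\mathsf c>0$ is a constant given in terms of the uniform spanning forest. The right-hand side is $-2$ times the cumulant of $-\frac{\mathsf c}2:\!\varphi^2\!:$, with $\varphi$ the Gaussian free field on $U$. So the factor $-2$ of [8] persists, but the derivatives disappear. The height field has scaling dimension $d-2$, and height one, with dimension $d$, is a degenerate case in which the analogue of $\mathsf c$ vanishes.

For every $d\ge3$ we also bound the $k$-point functions by a product over the points. The two-point results are

$$\operatorname{Cov}_\nu(\eta(0),\eta(x))=\begin{cases}O(|x|^{-4}\log^4|x|),&d=3,\\ O(|x|^{-4}\log^{-2}|x|),&d=4,\\ -(\mathsf c^2+o(1))\,G(0,x)^2,&d\ge5.\end{cases}\tag{2}$$

### Scaling limit

All three expressions in (2) are summable. We show that for $d\ge3$ the centered field of any local observable, rescaled by $\varepsilon^{-d/2}$, converges to a multiple of white noise. The multiple is non-zero for every non-constant function of one height.

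### Proof ideas

The heights near $x$ can be replaced by a local function of the spanning tree, unless one long path enters a neighborhood of $x$ and two disjoint long paths leave it. We bound the probability of this three-arm event by the capacity of a random walk range. This uses an averaging along the path, in the spirit of Lawler's estimates for a walk avoiding two others [20].

The local functions must then be decorrelated from each other and from the long paths. To do this we write the tree measure as a signed measure on cycle-rooted forests. Under it, a box entered by at most one relevant path can be resampled independently of the other boxes, and a mixing estimate valid for arbitrary directed boundary conditions gives the required gain. For $d\ge5$ the leading term comes from long cycles through the marked points, which produce the cyclic products in (1).

**Structure of the paper.** Section 2 contains the definitions, Section 3 the statements and Section 4 the proofs. Open problems are collected in Section 5. A combinatorial lemma is proved in the Appendix.

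## 2 Notation and preliminaries

**Notation.** Throughout, $d\ge3$ and $[k]=\{1,\dots,k\}$. Distances are measured in the supremum norm, $B(x,r)=\{y\in\mathbb Z^d:|y-x|_\infty<r\}$ and $B(r)=B(0,r)$. For $Q\subset\mathbb Z^d$, $\partial Q$ is its outer boundary and $\bar Q=Q\cup\partial Q$. A number is *dyadic* if it is a power of $2$. Unless stated otherwise, constants in $\lesssim$ depend only on $d$, the number of points and the observables.

Let $G_V$ be the inverse of the restriction to $V$ of $2d\,\mathrm{Id}$ minus the adjacency matrix, and let $G=G_{\mathbb Z^d}$. For finite $S$, let $\mathrm{es}_S(y)$ be the probability that simple random walk from $y$ never visits $S$; it is zero for $y\in S$. Put

$$w(S)=\det(G(x,y))_{x,y\in S},\qquad e_S(x)=\sum_{y\sim x}\mathrm{es}_S(y),\qquad\operatorname{cap}(S)=\sum_{x\in S}e_S(x).$$

For $r\ge1$ define

$$\vartheta(r)=\begin{cases}r^{-2},&d=3,\\ r^{-2}/\log(2r),&d=4,\\ r^{2-d},&d\ge5,\end{cases}\qquad\qquad\theta(r)=\begin{cases}\vartheta(r)\log^2(2r),&d=3,\\ \vartheta(r),&d\ge4,\end{cases}$$

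and set $\theta(0)=1$.

### 2.1 Sandpiles and spanning trees

A *digraph* on a finite set $V$ has arcs from $V$ to $V\cup\{s\}$, where $s$ is the sink. Loops and parallel arcs are allowed. A set $V\subset\mathbb Z^d$ is a digraph with its lattice arcs, those leaving $V$ being sent to $s$.

An *arrow configuration* selects one outgoing arc at each vertex. The *future* of a vertex is the path that starts there and follows the arrows. A *tree* is an arrow configuration without cycles. A *forest rooted at $A\subset V$* is a choice of arrows on $V\setminus A$ without cycles, and the *root* of $y$ is the first vertex of $A\cup\{s\}$ in its future. Given such a forest $\mathfrak f$, let $D_A(\mathfrak f)$ be the digraph on $A$ obtained by redirecting each arc $(x,y)$ with $x\in A$ to the root of $y$. For a tree $T$ we define $D_A(T)$ by forgetting the arrows on $A$.

**Definition 1 (Recurrent configurations).** Let $D$ be a digraph on $V$ with all out-degrees $2d$, and let $h\in[2d]^V$. Initially only $s$ is burnt. A vertex $x$ may burn once $h(x)$ exceeds the number of arcs from $x$ to unburnt vertices. We write $h\in\mathcal R(D)$ if all vertices eventually burn. The average of a function $g$ over $\mathcal R(D)$ is denoted by $\operatorname{av}(g;D)$.

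The final burnt set does not depend on the order of burning. For $V\subset\mathbb Z^d$, the measure $\nu_V$ is uniform on $\mathcal R(V)$. We write $\mathbb P$ and $\mathbb E$ for the law of a uniform tree $T$ on $V$ and its expectation.

The next lemma is a form of the burning bijection in stages of Priezzhev [27] and Járai and Werning [16]. For the count of $\mathcal R(D)$ see also [26]. We prove it in the Appendix.

**Lemma 1.** *Let $D$ be as in Definition 1, $A\subset V$ and $h\in[2d]^A$. The number of $\eta\in\mathcal R(D)$ with $\eta|_A=h$ equals the number of forests $\mathfrak f$ rooted at $A$ with $h\in\mathcal R(D_A(\mathfrak f))$. In particular $|\mathcal R(D)|$ is the number of trees of $D$, and for $V\subset\mathbb Z^d$ and $g:[2d]^A\to\mathbb R$,*

$$\nu_V(g)=\mathbb E[\operatorname{av}(g;D_A(T))].$$

### 2.2 Observables and white noise

A *local observable* is a function $g:[2d]^Q\to\mathbb R$ with $Q\subset\mathbb Z^d$ finite. We write $g(x)$ for its value on the heights in $x+Q$, and $\bar g=g-\nu(g)$.

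**Definition 2 (The amplitude).** Let $d\ge5$. Let $\mathbb E^Q$ refer to the forest on $\mathbb Z^d$ generated by Wilson's algorithm with roots $Q$ and $s=\infty$ [6], and let $D$ be the associated digraph on $Q$. For an infinite component $\mathcal T$ of the forest and $q\in Q$, let $D^{\mathcal T,q}$ be obtained from $D$ by sending the arcs that enter $\mathcal T$ to $q$ instead of $s$. Set

$$\zeta_g(\mathcal T,q)=\sum_{h\in\mathcal R(D^{\mathcal T,q})}\big(g(h)-\operatorname{av}(g;D)\big),$$

$$\mathsf c(g)=\lim_{z\to\infty}\frac{w(Q)}{G(z,0)}\sum_{q\in Q}\mathbb E^Q\Big[\mathbf 1\{q\text{ is the root of }z\}\sum_{\mathcal T}\zeta_g(\mathcal T,q)\Big].$$

Only components meeting $\partial Q$ contribute. The limit exists by Lemma 7.

We let $U\subset\mathbb R^d$ be a bounded connected open set with $\mathcal C^1$ boundary. Its Dirichlet Green's function for $-\Delta$ is $G_U$, and we write $U_\varepsilon=U/\varepsilon\cap\mathbb Z^d$ and $x_\varepsilon=\lfloor x/\varepsilon\rfloor$. White noise on $U$ is denoted by $W$, and $\mathcal C^\alpha_{\rm loc}(U)$ is the local Besov–Hölder space of [12].

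## 3 Main results

For $x_1,\dots,x_k\in V$, let $\ell_i$ be the distance from $x_i$ to $V^c\cup\{x_j:j\ne i\}$.

**Theorem 1.** *Let $d\ge3$ and let $g_1,\dots,g_k$ be local observables. There is a constant $C$ such that, for every finite $V\subset\mathbb Z^d$ and all $x_1,\dots,x_k$ at distance at least $C$ from $V^c$,*

$$\Big|\nu_V\Big(\prod_{i=1}^k\bar g_i(x_i)\Big)\Big|\le C\prod_{i=1}^k\theta(\ell_i).$$

For $d\ge5$ we identify the leading term.

**Theorem 2.** *Let $d\ge5$ and let $g_1,\dots,g_k$ be local observables. As $N\to\infty$, uniformly over finite $V$ and points with $\min_i\ell_i\ge N$,*

$$\nu_V\Big(\prod_{i=1}^k\bar g_i(x_i)\Big)=\prod_{i=1}^k\mathsf c(g_i)\cdot\det\big(G_V(x_i,x_j)-\mathbf 1_{i=j}G(0,0)\big)_{i,j\in[k]}+o\big(N^{(2-d)k}\big).$$

The case $k=1$ is the finite-size correction to $\nu_V(g(x))$.

**Corollary 1.** *Let $d\ge5$. As $x\to\infty$,*

$$\operatorname{Cov}_\nu(g_1(0),g_2(x))=-\big(\mathsf c(g_1)\mathsf c(g_2)+o(1)\big)G(0,x)^2.$$

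*For $k\ge2$ and distinct $x^{(1)},\dots,x^{(k)}\in U$, the joint cumulants under $\nu_{U_\varepsilon}$ satisfy*

$$\lim_{\varepsilon\to0}\varepsilon^{(2-d)k}\kappa\big(g_j(x^{(j)}_\varepsilon):j\in[k]\big)=(-1)^{k-1}\prod_{j=1}^k\mathsf c(g_j)\sum_\sigma\prod_{j=1}^kG_U\big(x^{(j)},x^{(\sigma(j))}\big),$$

*where $\sigma$ runs over the permutations of $[k]$ with a single cycle.*

These limits are non-trivial.

**Proposition 1.** *Let $d\ge5$ and let $g$ be a function of $\eta(0)$.*

1. *If $g$ is constant on $\{2,\dots,2d\}$, then $\mathsf c(g)=0$.*
2. *If $g$ is non-decreasing and not constant on $\{2,\dots,2d\}$, then $\mathsf c(g)>0$.*
3. *Let $\mathcal N$ be the number of unordered pairs of neighbors of $0$ that lie in distinct infinite components. The constant $\mathsf c=\mathsf c(\eta(0))$ in (1) equals $\lim_{z\to\infty}\mathbb E^{\{0\}}[\mathcal N\mid0\text{ is the root of }z]$.*

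Finally, define $\Psi^g_\varepsilon(x)=\varepsilon^{-d/2}\bar g(x_\varepsilon)$ for $x\in U$, under $\nu_{U_\varepsilon}$. We set it to zero where $x_\varepsilon+Q\not\subset U_\varepsilon$.

**Theorem 3.** *Let $d\ge3$. For local observables $g,g'$ the series $\chi(g,g')=\sum_{x\in\mathbb Z^d}\operatorname{Cov}_\nu(g(0),g'(x))$ converges absolutely. For every $\alpha<-d/2$, as $\varepsilon\to0$,*

$$\Psi^g_\varepsilon\xrightarrow{\ d\ }\sqrt{\chi(g,g)}\,W\qquad\text{in }\mathcal C^\alpha_{\rm loc}(U).$$

*Finitely many such fields converge jointly to a vector-valued white noise with covariance matrix $\chi$. If $g$ is a non-constant function of $\eta(0)$, then $\chi(g,g)>0$.*

## 4 Proofs

### 4.1 Previous results from the literature

**Random walk.** We use the standard estimates for Green's functions, hitting probabilities and exit distributions of boxes, as well as the Harnack and gradient estimates [21, Chapters 4–6]. For $S\subset B(r)$, $y\in B(r+1)$ and $z\notin B(4r)$ they give

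$$P_y(\text{leave }B(2r)\text{ before visiting }S)\lesssim\mathrm{es}_S(y),\qquad G_{\mathbb Z^d\setminus S}(z,y)\lesssim r^{2-d}\,\mathrm{es}_S(y).\tag{3}$$

For $d\ge5$ the walk almost surely has infinitely many cut times, that is, times at which its past and its future are disjoint [20].

If $\mathsf R_r$ is the range of the walk from $0$ before it leaves $B(r)$, then

$$E[\operatorname{cap}(\mathsf R_r)]\lesssim r^d\vartheta(r).\tag{4}$$

For $d=3$ this follows from $\operatorname{cap}(B(r))\lesssim r$, and for $d\ge5$ from $E|\mathsf R_r|\lesssim r^2$. For $d=4$, the range of $n$ steps has expected capacity $O(n/\log n)$ [20, 3], and (4) follows by subadditivity over blocks of $r^2$ steps.

**Loop-erased walk** [21, Chapter 9]. Let $\xi$ be a self-avoiding path from $y$, with last vertex $\xi^+$ and set of remaining vertices $\xi^-$ disjoint from $S$. Then

$$P_y(\text{the walk avoids }S\text{ and its loop-erasure begins with }\xi)=\frac{w(S\cup\xi^-)}{w(S)}\,\mathrm{es}_{S\cup\xi^-}(\xi^+).\tag{5}$$

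Summing over the paths $\xi$ stopped on leaving a given box yields

$$\sum_\xi w(S\cup\xi^-)\,\mathrm{es}_{S\cup\xi^-}(\xi^+)=w(S)\,\mathrm{es}_S(y).\tag{6}$$

If $\xi$ runs instead over the self-avoiding paths from $y$ to $y'$ inside a set $S'$ disjoint from $S$, then

$$\sum_\xi w(S\cup\xi)\ge w(S)\,G_{S'}(y,y').\tag{7}$$

**Trees and loops.** On any digraph that has a tree, Wilson's algorithm generates the uniform forest with given roots, whatever the order of the starting points [28]. Let $\mu$ be the unrooted loop measure of the random walk on the digraph, killed at $s$. Let $\tilde w(S)$ be the number of forests rooted at $S$ divided by the number of trees. By the matrix-tree theorem [21, Chapter 9],

$$\tilde w(S)=\prod_{v\in S}\deg(v)^{-1}\cdot\exp\mu(\text{loops meeting }S).\tag{8}$$

In particular $\tilde w$ is submultiplicative over disjoint sets. For $V\subset\mathbb Z^d$ we have $\tilde w(S)=\det(G_V(x,y))_{x,y\in S}$, and (8) holds for $w$ with the loop measure of $\mathbb Z^d$.

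**Lemma 2.** *Let $\mathcal K$ be a family of directed cycles. Let $\hat{\mathcal K}$ be the set of loops that visit, in cyclic order, all vertices of some cycle of $\mathcal K$. Then $1+\sum_{\gamma\in\mathcal K}\tilde w(\gamma)\le\exp\mu(\hat{\mathcal K})$.*

*Proof.* In Wilson's cycle-popping procedure, pop only cycles outside $\mathcal K$. The outcome is uniform on the arrow configurations all of whose cycles lie in $\mathcal K$ [28, 18]. It is therefore a tree with probability at most $(1+\sum_{\mathcal K}\tilde w(\gamma))^{-1}$.

On the other hand, it is a tree whenever the unrestricted procedure pops no cycle of $\mathcal K$. The loops erased in Wilson's algorithm can be realized as a Poisson process of intensity $\mu$, with each popped cycle erased from a single loop [21, Chapter 9], [22, Chapter 8]. So this event has probability at least $\exp(-\mu(\hat{\mathcal K}))$. ∎

**Tightness.** We use the following case of [12, Theorem 2.30]. Let $\Psi_\varepsilon$ be random locally bounded functions on $U$. Suppose that for every even $p$, every compact $U'\subset U$ and every bounded compactly supported $\psi$,

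$$\big\|\langle\Psi_\varepsilon,\psi(2^n(\cdot-x))\rangle\big\|_{L^p}\le C2^{-nd/2}\tag{9}$$

uniformly over $\varepsilon$, $n\ge0$ and $x$ such that the test function is supported in $U'$. Then $(\Psi_\varepsilon)$ is tight in $\mathcal C^\alpha_{\rm loc}(U)$ for all $\alpha<-d/2$.

### 4.2 Reduction to local functions of the tree

Take a common support $Q$ for the observables, put $Q_i=x_i+Q$, and abbreviate $g_i(x_i)$ to $g_i$. Fix a dyadic $\rho_0$ with $\bar Q\subset B(\rho_0/32)$. Let $K=K(d,k)$ be a large dyadic constant, chosen in Lemmas 4 and 6. We work with dyadic radii such that

$$\rho_0\le\rho_i\le r_i/K,\qquad\text{the boxes }B(x_i,4r_i)\text{ are disjoint subsets of }V,\tag{10}$$

and write $B_i=B(x_i,r_i)$.

For $I\subset[k]$ let $A_I=\bigcup_{i\in I}Q_i$, and let $\Gamma_I$ be the union of the futures of the vertices of $\bar A_I$. Define

$$\Phi_I=\operatorname{av}\Big(\prod_{i\in I}g_i\,;D_{A_I}(T)\Big),\qquad\Phi_\emptyset=1.$$

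Given $\rho$, call an arc $(x,y)$ with $x\in Q_i$ *long* if the future of $y$ leaves $B(x_i,\rho)$ before meeting $Q_i$. Let $D_i^\rho$ be obtained from $D_{Q_i}(T)$ by sending all long arcs to $s$, and put

$$F_i^\rho=\operatorname{av}(g_i;D_i^\rho).$$

This is a bounded function of the arrows in $B(x_i,\rho)$.

To combine observables with functions $Y_j$ of the tree we use the bracket

$$\Big\langle\prod_{i\in I}g_i\prod_{j\in J}Y_j\Big\rangle=\mathbb E\Big[\Phi_I\prod_{j\in J}Y_j\Big],\qquad I\cap J=\emptyset,$$

extended linearly in each factor. By Lemma 1, $\langle\prod_i\bar g_i\rangle=\nu_V(\prod_i\bar g_i)$. Inside a bracket, the product $\prod_{i\in I}(g_i-F_i^{\rho_i})$ is represented by

$$H_I=\sum_{I'\subset I}\Phi_{I'}\prod_{i\in I\setminus I'}(-F_i^{\rho_i}),$$

a bounded function of $\Gamma_I$.

For $i\in I$, the *three-arm event* $\mathcal A_i(\rho)$ is the event that $\Gamma_I$ contains two arc-disjoint directed paths of the following kind. The first comes from outside $B(x_i,\rho)$, visits $Q_i$ and leaves the box again. The second starts in $\bar Q_i$ and leaves the box. We take both paths to lie in the box except for their endpoints.

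**Lemma 3.** *If $i\in I$ and $\mathcal A_i(\rho)$ fails, then $F_i^{\rho'}=F_i^\rho$ for $\rho'\ge\rho$, and $\Phi_{I'}=\Phi_{I'\setminus\{i\}}F_i^\rho$ whenever $i\in I'\subset I$. Consequently $H_I$ vanishes outside $\bigcap_{i\in I}\mathcal A_i(\rho_i)$.*

*Proof.* Let $D=D_{A_{I'}}(T)$. It suffices to show that no long arc of $Q_i$ ends in $Q_i$ in $D$, and that

$$\mathcal R(D)=\mathcal R\big(D_{A_{I'\setminus\{i\}}}(T)\big)\times\mathcal R(D_i^\rho).\tag{11}$$

Suppose first that no path of $\Gamma_I$ leads from outside $B(x_i,\rho)$ to $Q_i$. Then neither a long arc of $Q_i$ nor an arc from another $Q_l$ ends in $Q_i$. The other sets burn independently of $Q_i$, and afterwards $Q_i$ burns as in $D_i^\rho$. This gives (11).

Suppose now that there is such a path. Since $\mathcal A_i(\rho)$ fails, the futures of all vertices of $\bar Q_i$ first leave the box at the same vertex. Hence all long arcs of $Q_i$ have the same head $v$ in $D$, and $v\notin Q_i$ because $T$ has no cycle. No vertex of $Q_i$ can burn before $v$. Once $v$ has burnt, $Q_i$ burns completely if and only if its heights lie in $\mathcal R(D_i^\rho)$. For the other vertices, arcs into $Q_i$ thus act as arcs into $v$, and this redirection produces $D_{A_{I'\setminus\{i\}}}(T)$. Again (11) follows.

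Finally, the terms $I'$ and $I'\setminus\{i\}$ cancel in $H_I$. ∎

### 4.3 Dependence on boundary conditions

We say that a digraph $\mathcal G$ *contains the box* $B(R)$ if each vertex of the box has exactly its $2d$ lattice arcs, and every arc entering the box from outside ends in its outermost layer. Arcs leaving the box may have arbitrary heads outside it. The digraph need not be reversible.

**Lemma 4.** *There is a law $\mathbb P_\infty$ on arrow configurations of $\mathbb Z^d$ with the following property, for $K$ large enough. Let $\mathcal G$ contain $B(R)$ and have a tree, and let $t$ be a choice of arrows on $B(\rho)$ with $\rho\le R/K$. Then the uniform tree of $\mathcal G$ satisfies*

$$\mathbb P_{\mathcal G}(t)=\mathbb P_\infty(t)\big(1+O((\rho/R)^{d-1})\big),$$

*uniformly in $\mathcal G$ and $t$.*

*Proof.* Put $\delta=(\rho/R)^{d-1}$ and $B=B(R)$. We may assume that $t$ has no cycle. It suffices to prove the estimate with the law $\mathbb P_B$ of the uniform tree on $B$ in place of $\mathbb P_\infty$. Indeed, $\mathbb P_\infty=\lim_{R\to\infty}\mathbb P_{B(R)}$ then exists and satisfies the claim.

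Let $P$ be the transition matrix of the walk on $\mathcal G$, and let $P^t$ be that of the walk forced to follow $t$ in $B(\rho)$. By the matrix-tree theorem,

$$\mathbb P_{\mathcal G}(t)=(2d)^{-|B(\rho)|}\frac{\det(\mathrm{Id}-P^t)}{\det(\mathrm{Id}-P)},$$

and $\mathbb P_B(t)$ is given by the same formula with the matrices restricted to $B$.

Let $u$ range over the outermost layer of $B(R/2)$, and $z$ over the arcs leaving $B$. Let $\mathbf X(u,z)$ and $\mathbf X^t(u,z)$ be the exit distributions of the two walks. Let $\mathbf Y(z,u)$ be the probability that the walk from the head of $z$ first enters $B(R/2)$ at $u$.

Take Schur complements on $B(R/2)$, and split the return kernel to this box according to whether the excursion leaves $B$. This shows that $\det(\mathrm{Id}-P)/\det(\mathrm{Id}-P|_B)$ equals $\det(\mathrm{Id}-\mathbf{XY})$ times a factor involving only vertices outside $B(R/2)$. The same factor appears for $P^t$, so

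$$\frac{\mathbb P_{\mathcal G}(t)}{\mathbb P_B(t)}=\frac{\det(\mathrm{Id}-\mathbf X^t\mathbf Y)}{\det(\mathrm{Id}-\mathbf{XY})}.$$

Let the row vector $\mathbf h$ be the exit distribution of simple random walk from $0$. By Harnack's inequality, $\mathbf X(u,z)\asymp\mathbf h(z)$. Along the $P^t$-walk, the harmonic function $\mathbf X(\cdot,z)$ is a martingale except during the intervals from a visit to $B(\rho)$ to the next exit from $B(2\rho)$. Each interval changes it by $O(\rho/R)\,\mathbf h(z)$. The expected number of intervals is $O(1)$ from any starting point, and $O((\rho/R)^{d-2})$ from $u$. Hence $|\mathbf X^t(u,z)-\mathbf X(u,z)|\lesssim\delta\,\mathbf h(z)$.

We can therefore fix $c>0$ and write $\mathbf X=c\mathbf 1\mathbf h+\mathbf E$ and $\mathbf X^t=c\mathbf 1\mathbf h+\mathbf E^t$. Here $0\le\mathbf E\lesssim\mathbf 1\mathbf h$ and $\mathbf E^t=(1+O(\delta))\mathbf E$ entrywise, and both matrices have row sums $1-c$. Let $\mathbf k=\mathbf 1-\mathbf{Y1}\ge0$. The determinant formula for a rank-one perturbation, together with $(\mathrm{Id}-\mathbf{EY})\mathbf 1=c\mathbf 1+\mathbf{Ek}$, gives

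$$\det(\mathrm{Id}-\mathbf{XY})=\exp\Big(-\sum_{n\ge1}\frac{\operatorname{tr}(\mathbf{EY})^n}n\Big)\cdot\sum_{n\ge0}\mathbf h(\mathbf{YE})^n\mathbf k,$$

and likewise for $\mathbf X^t$. All terms of the two series are non-negative. Moreover $\operatorname{tr}(\mathbf{EY})^n\lesssim(1-c)^n$ and $\mathbf h(\mathbf{YE})^n\mathbf k\lesssim(1-c)^n\mathbf{hk}$. Replacing $\mathbf E$ by $\mathbf E^t$ multiplies the $n$-th terms by $(1+O(\delta))^n$. For small $\delta$, both factors thus change by $1+O(\delta)$. ∎

### 4.4 Arm estimates

Consider a lattice path $\omega$ from $b$ to $a$ whose inner vertices are distinct and form the set $\omega^\circ$. We give it the weight

$$\mathsf m(\omega)=w(\omega^\circ)\,\mathrm{es}_{\omega^\circ}(a)\,\mathrm{es}_{\omega^\circ}(b).$$

It is a *chord* of a box if $\omega^\circ$ lies in the box and $a,b$ do not. By (6) and the monotonicity of $\mathrm{es}$, extending one end until it leaves a larger box, and summing over the extensions, does not increase the weight. Hence

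$$u(\rho)=\sum_{\omega\text{ chord of }B(\rho),\ 0\in\omega^\circ}\mathsf m(\omega)\,e_{\omega^\circ}(0)$$

is non-increasing in $\rho$.

**Lemma 5.** $u(\rho)\lesssim\rho^{d-2}\vartheta(\rho)$.

*Proof.* Let $\omega$ run over the paths obtained from a chord $\omega_0$ of $B(\rho)$ through $0$ by extending it backwards until it leaves $B(4\rho)$. Then

$$u(4\rho)\le\sum_\omega\mathsf m(\omega)\,e_{\omega_0^\circ}(0).$$

Fix $\delta\in(0,1)$, assume $\delta\rho\ge1$, and put $B'=B(b,\delta\rho)$. To reach $B'$ from $a$, the walk must first leave $B(2\rho)$. So by (3),

$$\mathrm{es}_{\omega^\circ}(a)\le\mathrm{es}_{\omega^\circ\cup B'}(a)+C\delta\,\mathrm{es}_{\omega_0^\circ}(a).$$

By (6), the second term contributes at most $C\delta\,u(\rho)$.

For the first term, note that the expected exit time from $B'\setminus\omega^\circ$, starting at $b$, equals the expected squared Euclidean displacement at that time. It is therefore at least $(\delta\rho)^2\mathrm{es}_{\omega^\circ}(b)$. By (7),

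$$w(\omega^\circ)\,\mathrm{es}_{\omega^\circ}(b)\,\mathrm{es}_{\omega^\circ\cup B'}(a)\le\frac{2d}{(\delta\rho)^2}\sum_{y\in B'}\sum_\xi w(\omega^\circ\cup\xi)\,\mathrm{es}_{\omega^\circ\cup\xi}(a),$$

where $\xi$ runs over self-avoiding paths from $y$ to $b$ in $B'\setminus\omega^\circ$. By (5), each summand is the probability that the infinite loop-erased walk $\gamma$ from $y$ begins with $\xi$ followed by $\omega$. For fixed $y$ these events are disjoint.

Write $\gamma(x)$ for the maximal subpath of $\gamma$ through $x$ inside $B(x,\rho)$. On the events above, $\gamma(0)=\omega_0^\circ$. By translation invariance, the first term contributes at most

$$\frac{2d}{(\delta\rho)^2}\,E_0\Big[\sum_{x\in\gamma\cap B(5\rho)}e_{\gamma(x)}(x)\Big].$$

Cut the underlying walk into segments at the successive times when it has moved a distance $\rho/2$. The vertices of $\gamma$ last visited during the $n$-th segment form a subpath $\gamma_n$, and $\gamma_n\subset\gamma(x)$ for all $x\in\gamma_n$. So $\sum_{x\in\gamma_n}e_{\gamma(x)}(x)\le\operatorname{cap}(\gamma_n)$, which is at most the capacity of the segment. The expected number of segments starting in $B(6\rho)$ is bounded. By (4) we arrive at

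$$u(4\rho)\le C\delta^{-2}\rho^{d-2}\vartheta(\rho)+C\delta\,u(\rho).$$

Replacing $\rho$ by $4\rho$ decreases $\rho^{d-2}\vartheta(\rho)$ by a factor of at most $4$. Choose $\delta$ with $C\delta\le1/8$ and iterate. ∎

We now allow cycles. Call a cycle *large* if it meets at least two of the boxes $B_i$. Let $\Omega$ be the set of pairs $(\tau,\mathcal C)$, where $\tau$ is an arrow configuration on $V$ all of whose cycles are large, and $\mathcal C$ is a subset of its cycles. Let $\mathbb M$ be the counting measure on $\Omega$ divided by the number of trees on $V$. Summing over $\mathcal C$ shows that, for any function $Y$ of $\tau$,

$$\mathbb E[Y]=\mathbb M\big[(-1)^{|\mathcal C|}Y\big].\tag{12}$$

**Lemma 6.** *Assume (10). Let $[k]=I\sqcup J$ and $J'\subset J$. For $j\in J'$ let $t_j$ be a choice of arrows on $B(x_j,\rho_j)$ without cycles. For $j\in J$ let $R_j\ge\rho_j$, and call a path from outside $B_j$ to $B(x_j,R_j)$ a $j$-crossing. Let $\mathcal E\subset\Omega$ be the event that*

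- *$\Gamma_I$ contains no cycle, and $\mathcal A_i(\rho_i)$ holds for all $i\in I$;*
- *$\tau$ extends $t_j$ for all $j\in J'$;*
- *for each $j\in J$ with $R_j\le r_j$, the union of $\Gamma_I$ and the cycles of $\tau$ contains two arc-disjoint $j$-crossings.*

*If $K$ is large enough, then*

$$\mathbb M(\mathcal E)\lesssim\prod_{i\in I}\vartheta(\rho_i)\prod_{j\in J}(R_j/r_j)^{2d-4}\prod_{j\in J'}\mathbb P_\infty(t_j).$$

*Proof.* By repeated use of Lemma 4, $T$ extends all the $t_j$ with probability $\asymp\prod_{J'}\mathbb P_\infty(t_j)$. Divide by this probability, and work on the digraph in which each vertex of $B(x_j,\rho_j)$, $j\in J'$, keeps only its arc in $t_j$. The walk, the uniform tree, $\mu$ and $\tilde w$ now refer to this digraph. For $\mathbf n\in\{0,1,2\}^J$ put

$$\pi(\mathbf n)=\prod_{j\in J}(R_j/r_j)^{(d-2)n_j}.$$

*Step 1: the walk.* A *passage* at $i$ lasts from a visit to $B(x_i,2r_i)$ until the next exit from $B(x_i,3r_i)$. From the end of a passage, simple random walk avoids $B(x_i,2r_i)$ with probability at least some $c>0$, and it visits $\bigcup_jB(x_j,\rho_j)$ with probability at most $Ck/K$. Choose $K$ with $Ck/K\le c/2$. Then the expected number of passages of our walk is bounded. Applying simple random walk estimates to each passage gives the following.

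(a) From outside $B_j$, the walk reaches $B(x_j,R_j)$ with probability $\lesssim(R_j/r_j)^{d-2}$.

(b) Let $i\in I$ and $S\subset B(x_i,\rho_i/4)$. From outside $B(x_i,\rho_i)$, the walk first enters $S$ through a given arc with tail $b$ with probability $\lesssim\rho_i^{2-d}\mathrm{es}_S(b)$. This uses (3).

(c) From any point of $B(x_i,2r_i)$, the passage ends at a given vertex with probability $\lesssim r_i^{1-d}$. For $i\in J'$ this uses the martingale argument in Lemma 4.

Consider the loops that meet two of the boxes $B_i$ and make $n_j$ successive $j$-crossings for every $j$. We claim that

$$\text{their }\mu\text{-mass is }\lesssim\pi(\mathbf n).\tag{13}$$

Root such a loop at the end $v$ of a passage at $i$, where $B_i$ is a box that it meets. There are $O(r_i^{d-1})$ choices of $v$. The walk from $v$ completes the crossings with probability $\lesssim\pi(\mathbf n)$ by (a). After that, the expected number of passages ending at $v$ is $O(r_i^{1-d})$ by (c). This proves (13).

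*Step 2: the cycles.* By (13) and Lemma 2, the sum of $\tilde w(\gamma)$ over large cycles with $n_j$ arc-disjoint $j$-crossings for every $j$ is $\lesssim\pi(\mathbf n)$.

On $\mathcal E$ the set $\Gamma_I$ is disjoint from the cycles, so each crossing lies in $\Gamma_I$ or in a single cycle. The normalized mass of the configurations with $\Gamma_I=\Gamma$ and cycles $\gamma_1,\dots,\gamma_m$ is

$$2^m\tilde w(\Gamma\cup\gamma_1\cup\dots\cup\gamma_m)\le\tilde w(\Gamma)\prod_{l=1}^m2\tilde w(\gamma_l).$$

Here $\tilde w(\Gamma)$ is the probability that $\Gamma_I=\Gamma$ in the uniform tree. At most $2k$ cycles are needed for the crossings, and the sum over the others is at most $\exp(2\sum_{\gamma\text{ large}}\tilde w(\gamma))\lesssim1$. It therefore remains to prove that, for the uniform tree,

$$\operatorname{Prob}\Big(\bigcap_{i\in I}\mathcal A_i(\rho_i),\ \Gamma_I\text{ has }n_j\text{ arc-disjoint }j\text{-crossings for all }j\Big)\lesssim\pi(\mathbf n)\prod_{i\in I}\vartheta(\rho_i).\tag{14}$$

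*Step 3: cutting out the arms.* On $\mathcal A_i(\rho_i)$, the first path contains a chord $\omega_i$ of $B(x_i,\rho_i/4)$ that meets $Q_i$, say from $b_i$ to $a_i$. Let $\xi_i$ be the second path, stopped on leaving this box at $a_i'$. Put $S_i=\omega_i^\circ\cup\xi_i^-$ and $S=\bigcup_iS_i$. By (8) and (13) with $\mathbf n=0$, we have $\tilde w(S)\lesssim\prod_iw(S_i)$.

Fix the paths $\omega_i$ and $\xi_i$. The remaining arrows form a forest rooted at $S$. Let $\Gamma'$ be the union of the futures, in this forest, of the vertices of $\mathcal S=\bar A_I\cup\{a_i,a_i':i\in I\}$. Then $\Gamma'$ contains the following arc-disjoint paths:

1. for each $i$, paths from $a_i$ and from $a_i'$ to the complement of $B(x_i,\rho_i)$;
2. the required crossings, each shortened to lie in its box $B_j$ except for its first vertex;
3. for each $i$, a path from the complement of $B(x_i,\rho_i)$ that ends with the first arc of $\omega_i$.

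At every non-root vertex of $\Gamma'$, declare the outgoing arc to be either the continuation of one incoming arc of $\Gamma'$ or, if the vertex is in $\mathcal S$, a beginning. By arc-disjointness we can do this so that each listed path is continued along itself and all $a_i,a_i'$ are beginnings. This cuts $\Gamma'$ into branches starting in $\mathcal S$, and each listed path lies in one branch.

Order the branches by increasing distance, in the forest, from their last vertex to the roots. Run Wilson's algorithm from their first vertices in this order. Whenever it outputs the given forest, these branches are its first loop-erased paths.

There are boundedly many possibilities for the list of starting points and for the sequence of listed paths on each branch. For each possibility, the independent walks of the algorithm must perform the corresponding movements in the same order. By the strong Markov property, (3), (a) and (b), the uniform forest rooted at $S$ contains paths 1–3 with probability

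$$\lesssim\pi(\mathbf n)\prod_{i\in I}\rho_i^{2-d}\,\mathrm{es}_{S_i}(a_i)\,\mathrm{es}_{S_i}(a_i')\,\mathrm{es}_{S_i}(b_i).$$

*Step 4: summation.* Multiply by $\prod_iw(S_i)$ and sum over $\xi_i$ using (6). The $i$-th factor is then at most

$$\rho_i^{2-d}\sum_{\omega_i}\mathsf m(\omega_i)\sum_{z\in\bar Q_i}\mathrm{es}_{\omega_i^\circ}(z).$$

Join $z$ to $\omega_i^\circ\cap Q_i$ by a shortest lattice path, and let $q$ be the first vertex of $\omega_i^\circ$ on it. Then $q\in B(x_i,\rho_0/32)$ and $\mathrm{es}_{\omega_i^\circ}(z)\lesssim e_{\omega_i^\circ}(q)$. Since $\omega_i$ extends a chord of $B(q,\rho_i/8)$ through $q$, the factor is $\lesssim\rho_i^{2-d}u(\rho_i/8)$. Lemma 5 now gives (14). ∎

### 4.5 Proof of Theorem 1

For dyadic $\rho>\rho_0$, let $Y_j^\rho$ be $F_j^\rho-F_j^{\rho/2}$ minus its $\mathbb P_\infty$-mean. Let $Y_j^{\rho_0}=F_j^{\rho_0}-\mathbb E_\infty F_j^{\rho_0}$. Then

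$$\bar g_j=(g_j-F_j^\rho)+\sum_{\rho_0\le\rho'\le\rho}Y_j^{\rho'}+\big(\mathbb E_\infty F_j^\rho-\nu(g_j)\big),\tag{15}$$

where the sum is over dyadic $\rho'$. Lemma 6 with $k=1$ gives $\mathbb P(\mathcal A_1(\rho))\lesssim\vartheta(\rho)$. Letting $V\uparrow\mathbb Z^d$ and using Lemmas 1 and 3, we obtain

$$\mathbb E_\infty|Y_j^\rho|\lesssim\vartheta(\rho),\qquad|\mathbb E_\infty F_j^\rho-\nu(g_j)|\lesssim\vartheta(\rho).\tag{16}$$

Put $\lambda(v)=v^2\log(2/v)$ if $d=3$, and $\lambda(v)=v^{d-1}$ if $d\ge4$.

**Proposition 2.** *Assume (10) and let $[k]=I\sqcup J$. Then*

$$\Big|\mathbb E\Big[H_I\prod_{j\in J}Y_j^{\rho_j}\Big]\Big|\lesssim\prod_{i\in I}\vartheta(\rho_i)\prod_{j\in J}\vartheta(\rho_j)\,\lambda(\rho_j/r_j).$$

*Proof.* Extend $H_I$ to $\Omega$ as the same function of $\Gamma_I$, with value zero if $\Gamma_I$ contains a cycle. The $Y_j^{\rho_j}$ are defined on $\Omega$ because no cycle lies inside one box. By (12), we must bound $\mathbb M[(-1)^{|\mathcal C|}H_I\prod_jY_j^{\rho_j}]$.

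Let $\Lambda$ be the union of $\Gamma_I$ and the cycles in $\mathcal C$. Call $v\in B_j$ an *entrance* if a directed path in $\Lambda$ leads from another box $B_l$ to $v$, with its inner vertices outside all boxes. The *destination* of a vertex of $B_j$ is the first vertex of its future in $\{s\}\cup\bigcup_{l\ne j}B_l$. It exists because all cycles are large.

Let $j\in J$ and $R\le r_j$. Follow the future of each entrance of $B_j$ until it reaches $B(x_j,R)$ or its destination. The vertices reached in $B(x_j,R)$ are the *tips* at radius $R$. Two distinct tips give two arc-disjoint paths in $\Lambda$ from outside $B_j$ to $B(x_j,R)$.

Let $R_j^*$ be the largest dyadic $R\in[K\rho_j,r_j]$ with at most one tip. If there is no such $R$, call $j$ *crowded*. If $j$ is not crowded, freeze the arrows used in following the entrances for $R=R_j^*$. The other arrows of $B_j$ are *free*; they include all arrows in $B(x_j,R_j^*)$. A *$j$-move* changes the free arrows of $B_j$, subject to two conditions: all cycles remain large, and the tip, if there is one, keeps its destination.

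A $j$-move preserves the destination of every entrance of $B_j$. So for each vertex of $\Lambda$ in another box, it preserves the sequence of vertices of $\bigcup_{l\ne j}B_l$ in its future. In particular every cycle of $\mathcal C$ turns into a cycle with the same vertices in the other boxes, and we take these cycles as the new $\mathcal C$. It follows that a move preserves $|\mathcal C|$, $H_I$ and the entrances of all boxes. Hence it also preserves the crowded indices, the radii $R_l^*$ and the frozen arrows.

Whether a choice of free arrows in $B_j$ is allowed does not depend on the free arrows of the other boxes. The moves therefore partition $\Omega$ into classes, each of which is a product, over the non-crowded $j$, of sets of allowed choices. On each class, $(-1)^{|\mathcal C|}H_I$ and the $Y_j^{\rho_j}$ with $j$ crowded are constant.

The allowed choices in $B_j$ are the trees of the following digraph. Delete the unused arcs at the frozen vertices and at the vertices outside all boxes. Regard $s$ and the vertices of the other boxes as roots. If there is no tip, merge all roots into one sink. If there is a tip, take its destination as the sink, and give every other root a single arc to the tip. Any other destination of the tip would then close a cycle.

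This digraph contains the box $B(x_j,R_j^*)$, since the tip lies in the outermost layer. By Lemma 4 and (16), the average of $Y_j^{\rho_j}$ over the class is $O\big(\vartheta(\rho_j)(\rho_j/R_j^*)^{d-1}\big)$.

Replace $Y_j^{\rho_j}$ by this average for each non-crowded $j$, and then take absolute values. Fix the set $J'$ of crowded indices and the radii $R_j^*$. For $j\in J'$, decompose $|Y_j^{\rho_j}|$ according to the arrows $t_j$ in $B(x_j,\rho_j)$. Apply Lemmas 3 and 6, with $R_j=K\rho_j$ for $j\in J'$ and $R_j=2R_j^*$ otherwise. After summing over $J'$ and the radii, each $i\in I$ contributes $O(\vartheta(\rho_i))$. By (16), each $j\in J$ contributes

$$\lesssim\vartheta(\rho_j)\sum_{\substack{K\rho_j\le R\le r_j\\R\text{ dyadic}}}(\rho_j/R)^{d-1}(R/r_j)^{2d-4}\lesssim\vartheta(\rho_j)\,\lambda(\rho_j/r_j).\qquad∎$$

*Proof of Theorem 1.* Suppose first that all $\ell_i\ge16K\rho_0$. Take $r_i$ dyadic in $(\ell_i/16,\ell_i/8]$, and insert (15) with $\rho=r_i/K$ into $\langle\prod_i\bar g_i\rangle$. In each term, bound the constant factors by (16) and the remaining bracket by Proposition 2. The theorem follows because

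$$\vartheta(r/K)+\sum_{\rho\le r\text{ dyadic}}\vartheta(\rho)\lambda(\rho/r)\lesssim\theta(r).$$

The general case follows by induction on $k$. If $x_i$ and $x_j$ are within distance $16K\rho_0$, then $\bar g_i(x_i)\bar g_j(x_j)=\bar g'(x_i)+\nu(g')$ for one of finitely many local observables $g'$. This reduces the claim to $k-1$ and $k-2$ points, since $\theta(\ell_i)\theta(\ell_j)\asymp1$ and $\theta$ is non-increasing up to a constant. ∎

### 4.6 Proofs of Theorem 2, Corollary 1 and Proposition 1

Let $d\ge5$ and $\min_i\ell_i\ge N$. Take all $r_i$ equal to the dyadic $r\in(N/16,N/8]$. Fix $0<\delta\le1/(16K)$, and take all $\rho_i$ equal to the dyadic $\rho\in(\delta N/2,\delta N]$. Put

$$M_{li}=G_V(x_l,x_i)-\mathbf 1_{l=i}\,G_{B(\rho)}(0,0).$$

**Lemma 7.** *The limit in Definition 2 exists. For fixed $\delta$ and $I\subset[k]$, uniformly as $N\to\infty$,*

$$\mathbb E[H_I]=\prod_{i\in I}\mathsf c(g_i)\cdot\det(M_{li})_{l,i\in I}+o\big(N^{(2-d)|I|}\big).$$

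*Proof.* In this proof constants may depend on $\delta$, and all indices lie in $I$. Write $A=A_I$.

*Step 1: principal walks.* For a forest rooted at $A$, let $\hat H$ be the sum of $H_I$ over all its completions to a tree. This is a bounded function, and $\mathbb E[H_I]$ equals $\det(G_V|_A)$ times its mean under the uniform forest. As $N\to\infty$ we have $\det(G_V|_A)\to w(Q)^{|I|}$.

Let $P_i$ be the set of $y\in\partial A$ whose path in the forest ends in $Q_i$ and is not contained in $B(x_i,\rho)$. By Lemma 3, $\hat H=0$ unless every $P_i$ is non-empty. Order $\partial A$, using the same order on each translate of $\partial Q$. Decompose according to the first element $y_i$ of each $P_i$ and its root $q_i\in Q_i$. Define $\sigma:I\to I$ by $y_i\in\partial Q_{\sigma(i)}$.

For fixed $(y_i,q_i)_{i\in I}$, run Wilson's algorithm first from the $y_i$ and then from the rest of $\partial A$. Use independent walks stopped on $A\cup V^c$, and call those from the $y_i$ *principal*. On the event considered, the principal paths have different roots, so they do not merge. We may thus restrict the $i$-th principal walk to the event that it stops at $q_i$ and is not contained in $B(x_i,\rho)$. This event has probability $O(N^{2-d})$.

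Under the resulting product measure, call an event *negligible* if its mass is an arbitrarily small multiple of $N^{(2-d)|I|}$ once the parameters $L,m,n$ below, and then $N$, are taken large in this order.

*Step 2: localization.* Fix a finite set $S$ and $v,v'\notin S$. Give a path of length $j$ the weight $(2d)^{-j-1}$. Consider the paths from $x_l+v$ to $x_i+v'$ in $V\setminus\bigcup_{i'}(x_{i'}+S)$ that are not contained in $B(x_i,\rho)$. Their total weight is

$$\mathrm{es}_S(v)\,\mathrm{es}_S(v')\,M_{li}+o(N^{2-d}).\tag{17}$$

For $S=\emptyset$ this follows from the gradient estimate, because the weight is $O(N^{2-d})$ and harmonic in each of $v,v'\in B(\rho/2)$. For general $S$, paths that make a second trip from distance $\rho$ to one of the sets $x_{i'}+S$ have weight $O(N^{4-2d})$. Among the other paths, we subtract those that visit $x_l+S$ before the long trip, decomposing at the first visit, and those that visit $x_i+S$ after it, decomposing at the last visit. This produces the two escape probabilities.

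We use the following four facts.

(i) *The ends of the walks decouple.* By (17) with $S=Q$, the first $n$ steps and the reversed last $n$ steps of the $i$-th principal walk have joint measure $M_{\sigma(i)i}$ times a product measure, up to $o(N^{2-d})$. The first factor is the law of an infinite walk from $y_i$, restricted to avoid $Q_{\sigma(i)}$. The second is $2d$ times the law of an infinite walk from $q_i$, restricted never to return to $Q_i$.

By (17) with $S$ a box, it is negligible that the middle part of a principal walk comes within distance $m+\rho_0$ of any $x_l$. The same holds for the other walks after their first $n$ steps.

(ii) *Different walks meet only near the points $x_l$.* Let $\phi(v)=\sum_lG(x_l,v)$ and $O_L=\bigcup_lB(x_l,L)$. A non-principal walk visits $v$ with probability $\lesssim\phi(v)$. A principal walk does so with mass $\lesssim N^{2-d}\phi(v)$. If $\sigma(i)\ne i$, this follows from the bound $G(x_{\sigma(i)},v)G(v,x_i)$. If $\sigma(i)=i$, split the walk at its exit from $B(x_i,\rho)$ and use $(G-G_{B(x_i,\rho)})(y_i,v)\lesssim\rho^{2-d}$.

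Since $\sum_{v\notin O_L}\phi(v)^2\lesssim L^{4-d}$, intersections of different walks outside $O_L$ are negligible.

(iii) *A principal walk with $\sigma(i)=i$ acts as two walks.* Let $B^*=B(x_i,\rho+N^{3/4})$. By the gambler's ruin estimate, the walk stays in $B^*$ with mass $O(N^{2-d-1/4})$. Otherwise, split it into two halves at its first exit from $B^*$. The halves meet at $v\in B(x_i,\rho)$ with mass $\lesssim G(x_i,v)^2\operatorname{dist}(v,(B^*)^c)^{2-d}$. The sum over $v\in B(x_i,\rho)\setminus O_L$ is $\lesssim N^{2-d}(L^{4-d}+N^{-1/2})$, so such meetings are negligible.

If the second half hits the loop-erasure of the first half in $O_L$, the long excursion is erased and $y_i\notin P_i$. If it does not, consider the vertex of the final loop-erased path whose erased loop covers the splitting time. It is visited by both halves and lies on the loop-erasure of the first, so it is outside $B(x_i,\rho)$, and $y_i\in P_i$. Near $x_i$, the constraint is thus the same as for two principal walks that must not merge.

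(iv) *Loop-erasure is local.* With probability close to one, each infinite walk in (i), and each non-principal walk that escapes, has a cut time before time $m$ and after its last visit to the box of radius $L$. By (i), these are also cut times of the actual walks, or of the halves in (iii). Outside a negligible event, the loop-erased paths inside $O_L$ and all mergers are therefore determined by the first and last $n$ steps.

These facts describe the forest outside a negligible event. Near each $x_l$ it is generated by Wilson's algorithm from the ends of the walks located there. The principal paths must not merge, and the pictures at different points are independent. All long arcs of $Q_l$ lead to $s$, except those that join a principal path starting from $\partial Q_l$. The requirement that $y_i$ be first in $P_i$ concerns only the picture at $x_{\sigma(i)}$.

*Step 3: the value of $\hat H$.* If some $l$ is not in the image of $\sigma$, all long arcs of $Q_l$ lead to $s$. The second case in the proof of Lemma 3, with $v=s$, then gives $\hat H=0$. So we may assume that $\sigma$ is a permutation. In that case $\hat H$ factorizes over the cycles of $\sigma$, and it suffices to compute it when $\sigma$ is a single cycle on $I$.

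Write $D_l=D_l^\rho$. Let $D_l'$ be obtained from $D_l$ by sending the arcs that join the outgoing principal path to $q_l$. The set $\mathcal B_l=\mathcal R(D_l)\setminus\mathcal R(D_l')$ consists of the configurations in $\mathcal R(D_l)$ for which $q_l$ cannot burn without these arcs. Put

$$n_l=|\mathcal R(D_l)|,\qquad\alpha_l=F_l^\rho,\qquad p_l=|\mathcal B_l|,\qquad\beta_l=\sum_{h\in\mathcal B_l}g_l(h).$$

By Lemma 1, $D_l$ has $n_l$ trees, and $p_l$ of them are not trees of $D_l'$. These are the trees in which the future of $q_l$ continues along the outgoing principal path.

Fix $I'\subset I$ and trees of $D_l$ for $l\notin I'$. If one of these trees leads $q_l$ to $s$, the cycle is broken, and the recurrent set on $A_{I'}$ is $\prod_{i\in I'}\mathcal R(D_i)$. Otherwise the fire goes around the cycle if and only if some $q_i$ can burn unaided, and the recurrent set is $\prod_{I'}\mathcal R(D_i)\setminus\prod_{I'}\mathcal B_i$. By Lemma 1, the sum of $\Phi_{I'}$ over all completions is therefore

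$$\prod_{i\in I'}n_i\alpha_i\prod_{l\notin I'}n_l-\prod_{i\in I'}\beta_i\prod_{l\notin I'}p_l.$$

Multiply by $\prod_{l\notin I'}(-\alpha_l)$ and sum over $I'$. The first terms cancel, and we get

$$\hat H=(-1)^{|I|-1}\prod_{l\in I}(p_l\alpha_l-\beta_l),\qquad p_l\alpha_l-\beta_l=\sum_{h\in\mathcal R(D_l')}(g_l(h)-\alpha_l).$$

For a general permutation the sign is $\operatorname{sgn}\sigma$. The $l$-th factor is $\zeta_{g_l}(\mathcal T,q_l)$ evaluated in the local picture, where $\mathcal T$ is the component of the outgoing principal path.

*Step 4: the local factors.* Summing over the $y_i$ and $q_i$, we find that a permutation $\sigma$ contributes $\operatorname{sgn}\sigma\prod_iM_{\sigma(i)i}$ times a product of local factors, into each of which we absorb one factor $w(Q)$. A priori a local factor could depend on whether the incoming or the outgoing principal walk is run first.

Now consider Definition 2, and label each $\mathcal T$ by its first vertex $y$ in $\partial Q$. Run the walks from $z$ and $y$ first, in either order, and then the other walks from $\partial Q$. Facts (i), (ii) and (iv) apply with $G(z,0)$ in place of $M$; the intersection sum in (ii) becomes $O(L^{4-d}+|z|^{4-d})$. So the limit in Definition 2 exists and equals the local factor for the chosen order. The law of the forest does not depend on that order. Hence the local factor at $x_l$ is $\mathsf c(g_l)$ in both cases, and the sum over $\sigma$ is the stated determinant. ∎

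*Proof of Theorem 2.* Let $Z_i=F_i^\rho-\mathbb E_\infty F_i^\rho=\sum_{\rho'\le\rho}Y_i^{\rho'}$. The factors assigned to the terms of this sum by Proposition 2 add up to

$$\sum_{\rho'\le\rho}(\rho')^{2-d}(\rho'/r)^{d-1}\lesssim\delta N^{2-d}.$$

The factors for all terms of the expansion (15) of $\bar g_i$ at radius $r/K$ add up to $O(N^{2-d})$. Therefore, with a constant independent of $\delta$,

$$\Big\langle\prod_i\bar g_i\Big\rangle=\Big\langle\prod_i(\bar g_i-Z_i)\Big\rangle+O\big(\delta N^{(2-d)k}\big).$$

We have $\bar g_i-Z_i=(g_i-F_i^\rho)-m_i$, where $m_i=\nu(g_i)-\mathbb E_\infty F_i^\rho$. Lemma 7 with $I=\{i\}$ and $V\uparrow\mathbb Z^d$ gives

$$m_i=\mathsf c(g_i)\,\Delta+o(N^{2-d}),\qquad\Delta=G(0,0)-G_{B(\rho)}(0,0).$$

By Lemma 7 again,

$$\Big\langle\prod_i(\bar g_i-Z_i)\Big\rangle=\sum_{I\subset[k]}\mathbb E[H_I]\prod_{j\notin I}(-m_j)=\prod_i\mathsf c(g_i)\cdot\det(M-\Delta\,\mathrm{Id})+o\big(N^{(2-d)k}\big).$$

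The matrix $M-\Delta\,\mathrm{Id}$ is the one in the theorem. Let $N\to\infty$ and then $\delta\to0$. ∎

*Proof of Corollary 1.* For the covariance, take $k=2$ and let $V\uparrow\mathbb Z^d$. For the cumulants, the asymptotics of $G$ and the invariance principle give

$$\varepsilon^{2-d}G_{U_\varepsilon}(x_\varepsilon,y_\varepsilon)\to G_U(x,y)\quad(x\ne y),\qquad\varepsilon^{2-d}(G_{U_\varepsilon}-G)(x_\varepsilon,x_\varepsilon)\to(G_U-G_{\mathbb R^d})(x,x).$$

So the rescaled moments converge to the principal minors of a fixed matrix, multiplied by the amplitudes. The cycle expansion of a determinant has the form of the expansion of moments in cumulants. The limiting cumulant is thus the sum over permutations with a single cycle, each with sign $(-1)^{k-1}$. ∎

*Proof of Proposition 1.* Take $Q=\{0\}$. Suppose that $n$ neighbors of $0$ lie in infinite components, and that $p$ of them lie in $\mathcal T$. Then $\mathcal R(D)$ and $\mathcal R(D^{\mathcal T,0})$ consist of the $n$ and the $n-p$ largest heights respectively. If $0$ is the root of a distant vertex $z$, then $n\le2d-1$. This proves the first claim.

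For $g=\eta(0)$ we get $\zeta_g(\mathcal T,0)=p(n-p)/2$, and the sum over $\mathcal T$ is $\mathcal N$. The root of $z$ is $0$ with probability $G(z,0)/G(0,0)$, which proves the third claim.

For $g$ as in the second claim, $\zeta_g\ge0$, with strict inequality if $n=2d-1$ and $0<p<n$. In the limiting picture of Lemma 7 this occurs if the reversed incoming walk and the walks from the other $2d-1$ neighbors avoid $0$ and each other. That event has positive probability: force the walks to follow the $2d$ half-axes for $L$ steps, after which any intersection or return has probability $O(L^{4-d})$. ∎

### 4.7 Proof of Theorem 3

In every dimension $d\ge3$,

$$\sum_{x\in\mathbb Z^d}\theta(|x|_\infty)^2<\infty,\qquad\sum_{x\in B(L)}\theta(|x|_\infty)=o(L^{d/2}),\qquad\theta(L)=o(L^{-d/2}).\tag{18}$$

Theorem 1 with $k=2$ and $V\uparrow\mathbb Z^d$ gives the upper bounds in (2) and the absolute convergence of $\chi$.

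**Summing the moments.** Let $k\ge2$, and let $x_1,\dots,x_k$ range over a set of diameter at most $L$ at distance $\gtrsim L$ from $V^c$. Join each $i$ to the index of the nearest other point, breaking ties by the smallest index. Each component of the resulting directed graph consists of one cycle of length two with trees attached.

Apply Theorem 1 and sum over the positions, starting from the leaves. By (18), a component with $m$ vertices contributes $O(L^d)\cdot o(L^{d/2})^{m-2}$. Hence

$$\sum_{x_1,\dots,x_k}\Big|\nu_V\Big(\prod_i\bar g_i(x_i)\Big)\Big|\lesssim L^{dk/2}.\tag{19}$$

Moreover, the graphs other than perfect matchings contribute $o(L^{dk/2})$. The matchings in which some pair is at distance more than $R$ contribute $\lesssim L^{dk/2}\sum_{|x|_\infty>R}\theta(|x|_\infty)^2$.

**Tightness.** If $2^{-n}\ge\varepsilon$, then (19) with $L\asymp2^{-n}/\varepsilon$ gives (9). If $2^{-n}<\varepsilon$, the left-hand side of (9) is $\lesssim\varepsilon^{-d/2}2^{-nd}\le2^{-nd/2}$, because $g$ is bounded.

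**Finite-dimensional distributions.** Let $f_1,\dots,f_k\in\mathcal C_c^\infty(U)$, and consider the mean of $\prod_i\langle\Psi_\varepsilon^{g_i},f_i\rangle$. For $k=1$ it tends to zero by Theorem 1 and (18). For $k\ge2$, the estimates above with $L\asymp1/\varepsilon$ allow us to restrict the sum to points forming pairs at distance at most $R$. The error vanishes as $\varepsilon\to0$ and then $R\to\infty$. By counting, we may also assume that different pairs are at distance at least $\varepsilon^{-1/2}$.

Each product $\bar g_i(x_i)\bar g_j(x_j)$ over a pair is one of finitely many local observables. By Theorem 1 applied to these observables, the moment equals the product of the $\nu$-covariances of the pairs, up to a uniform $o(1)$. Passing to Riemann sums and letting $R\to\infty$, we obtain the limit

$$\sum_{\text{perfect matchings of }[k]}\ \prod_{\{i,j\}}\chi(g_i,g_j)\int_Uf_if_j.$$

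These are the moments of the claimed Gaussian vector, and they determine its law.

**Non-degeneracy.** Let $g$ be a non-constant function of $\eta(0)$. Call $x\in3\mathbb Z^d$ *shielded* if $B(x,2)\subset V$ and all other sites of this cube have height $2d$. Raising heights preserves recurrence, so each such $x$ with $B(x,2)\subset V$ is shielded with probability at least $(2d)^{-3^d}$.

The center is never the first site of its cube to burn. If it is shielded, then once any other site of the cube burns, the whole cube burns, whatever $\eta(x)$ is. So, given the set of shielded sites and all other heights, the shielded heights are independent and uniform on $[2d]$. The conditional variance formula gives $\liminf_{\varepsilon\to0}\operatorname{Var}\langle\Psi_\varepsilon^g,f\rangle\ge c\int_Uf^2$ for some $c>0$. Hence $\chi(g,g)>0$. ∎

## 5 Discussion and open questions

For $d\ge5$, Theorem 2 and Proposition 1 show that the function $\theta$ in Theorem 1 is optimal. For $d=3$ and $d=4$ we have proved upper bounds only.

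In $d=4$ we expect the long cycles of Lemma 7 to remain dominant, so that (1) should hold with an additional factor $\log(1/\varepsilon)$ per point in the normalization.

In $d=3$ we expect the height covariance to be of order $|x|^{-4}$, with the logarithms in (2) coming only from our sums over scales. Macroscopic loop-erased paths interact in this dimension, so there is no reason for the limit to be determinantal. It would be interesting to construct this limit and to decide whether it is Möbius covariant with scaling dimension $2$.

Our arguments use transience throughout and do not cover $d=2$.

## Appendix: Proof of Lemma 1

First let $V=A\cup\{v\}$. For an arc $e$ out of $v$ that is not a loop, let $D/e$ be the digraph on $A$ obtained by sending all arcs into $v$ to the head of $e$.

Fix $h\in[2d]^A$ and burn as much as possible while keeping $v$ unburnt. Let $X\subset A\cup\{s\}$ be the burnt set, and let $n$ be the number of arcs from $v$ into $X$. Call $h$ *completable* if all of $A$ burns once $v$ is declared burnt.

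The configuration $h$, extended by $\eta(v)$, is recurrent if and only if $h$ is completable and $\eta(v)>2d-n$. In $D/e$, the arcs into $v$ count as burnt exactly when the head of $e$ has burnt. So $h\in\mathcal R(D/e)$ if and only if $h$ is completable and the head of $e$ lies in $X$. The number of recurrent extensions and the number of arcs $e$ with $h\in\mathcal R(D/e)$ are thus both $n$ if $h$ is completable, and both zero otherwise.

For general $V$, eliminate the vertices of $V\setminus A$ one at a time. The sequences of arcs that are not loops at the moment of elimination are exactly the forests $\mathfrak f$ rooted at $A$, and the final digraph is $D_A(\mathfrak f)$. This proves the first claim. The case $A=\emptyset$ shows that $|\mathcal R(D)|$ is the number of trees. Consequently each $\mathfrak f$ has $|\mathcal R(D_A(\mathfrak f))|$ completions to a tree, which gives the last formula. ∎
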